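\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{hyp}{Hypothesis $abc_D$}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\PrePer}{\operatorname{PrePer}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\disc}{\operatorname{disc}}
\renewcommand{\labelenumi}{(\Alph{enumi})}
\numberwithin{equation}{section}

\title[Strong uniform boundedness for quadratic polynomials]{Preperiodic points for quadratic polynomials over number fields of bounded degree}
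\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Morton and Silverman conjectured that the number of $K$-rational preperiodic points of a quadratic polynomial over a number field $K$ is bounded in terms of $[K:\bbQ]$ alone. We deduce this analogue of Merel's theorem, in every degree and with no restriction on periods, from the three-term $abc$ inequality for fields of bounded degree, allowing an arbitrary power of the discriminant in that inequality. The same argument gives Silverman's lower bound for the canonical height, again uniformly in $K$. It follows, under the same hypothesis, that the conjectured classification of preperiodic graphs over quadratic fields holds for all but finitely many parameters. The uniformity in $K$ comes from an unconditional theorem: if $c$ and a point of large period for $z^2+c$ generate a field of bounded degree, then the logarithm of the discriminant of that field is negligible compared with the height of $c$.
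\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be a number field, let $f \in K(z)$ have degree at least two, and write $f^n$ for its $n$th iterate. A point of $\bbP^1(K)$ is \textbf{preperiodic} if its forward orbit under $f$ is finite. These points form a set $\PrePer(f,K)$, which is finite by a theorem of Northcott. When $f$ is a polynomial, we let $G(f,K)$ be the directed graph with vertex set $\PrePer(f,K) \setminus \{\infty\}$ and edges $\alpha \to f(\alpha)$. Merel \cite{merel} bounded the $K$-rational torsion of an elliptic curve in terms of $[K:\bbQ]$, and the dynamical counterpart of his theorem is the following.

\begin{conj}[Morton--Silverman \cite{ms94}]\label{conj:ubc}
The cardinality of $\PrePer(f,K)$ is bounded in terms of $\deg f$ and $[K:\bbQ]$.
\end{conj}

The basic case is that of quadratic polynomials, each of which is conjugate over $K$ to some
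\[ f_c(z) := z^2 + c, \qquad c \in K. \]
Poonen \cite{poonen} found all the graphs $G(f_c,\bbQ)$ with no cycle of length greater than three. Over quadratic fields, the computations of Doyle, Faber, and Krumm \cite{dfk} led to a precise prediction.

\begin{conj}[{\cite[Conj. 1.4]{doyle}}]\label{conj:quad}
If $K$ is a quadratic field and $c \in K$, then $G(f_c,K)$ is one of the $46$ graphs of \cite[App. A]{doyle}. In particular, $\#\PrePer(f_c,K) \le 15$.
\end{conj}

Doyle \cite{doyle} reduced the part of Conjecture~\ref{conj:quad} that concerns cycles of length at most four to the study of ten curves. Doyle and Poonen \cite{dp} later showed, in every degree, that a bound on the periods would give a bound on the number of preperiodic points. The difficulty is therefore to exclude long cycles.

Over function fields this has been done; see \cite{dp} and, for general one-parameter families, Ji and Xie \cite{jx}. Over a \emph{fixed} number field, Looper \cite{looper1} obtained uniform boundedness for $z^d + c$ from the $abc$ conjecture when $d \ge 5$. For $d = 2$, and later for all polynomials \cite{looper2}, she assumed the $abcd$ conjecture, a higher-dimensional case of Vojta's conjectures. Zhang \cite{zhang} recently treated $z^d + c$ unconditionally when $d \ge 4$, and when $d = 3$ and $\sqrt{-3} \notin K$. His bounds depend on $K$, and his unconditional results do not include $d = 2$.

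In this article we obtain a bound for $d = 2$ that depends only on $[K:\bbQ]$, using only the three-term $abc$ inequality. Let $h$ be the absolute logarithmic Weil height. For $u \in K \setminus \{0,1\}$, put
\[
\rad_K(u) := \frac{1}{[K:\bbQ]} \sum_{\mathfrak p} \log \mathrm{N}\mathfrak p, \qquad \delta_K := \frac{\log |\disc K|}{[K:\bbQ]},
\]
where $\mathfrak p$ runs over the primes of $K$ at which $u$ or $1-u$ is not a unit.

\begin{hyp}
For every $\varepsilon > 0$ there is a constant $C = C(D,\varepsilon)$ such that
\begin{equation}\label{eq:abc}
h(u) \le (1+\varepsilon)\rad_K(u) + C(1 + \delta_K)
\end{equation}
for every number field $K$ of degree at most $D$ and every $u \in K \setminus \{0,1\}$.
\end{hyp}

For $D = 1$ this is the conjecture of Masser and Oesterl\'e. In general it is a weak form of Vojta's inequality for $\bbP^1 \setminus \{0,1,\infty\}$ \cite{vojta}, in which the coefficient of $\delta_K$ is $1 + \varepsilon$. Write $\hhat_c$ for the canonical height attached to $f_c$. Our main result is the following.

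\begin{thm}\label{thm:main}
Let $D \ge 1$, and assume $abc_D$. There are constants $B(D)$ and $\gamma(D) > 0$ such that, for every number field $K$ of degree at most $D$ and every $c \in K$,
\begin{enumerate}
\item $\#\PrePer(f_c,K) \le B(D)$; and
\item $\hhat_c(\alpha) \ge \gamma(D)\max\{1,h(c)\}$ for every $\alpha \in K$ that is not preperiodic for $f_c$.
\end{enumerate}
\end{thm}

Part (A) is Conjecture~\ref{conj:ubc} for quadratic polynomials. Part (B) is Silverman's dynamical Lang conjecture \cite[Conj. 4.98]{silverman} for this family, in a form that is uniform in $K$.

\begin{rem}\label{rem:abc}
A proof of the $abc$ conjecture has recently been announced by OpenAI. It is invoked over arbitrary number fields in \cite{h10}, and \cite[\S 3.1]{ten} quotes an explicit truncated height inequality whose general form has root-discriminant terms. We know these results only through those two articles, and we have not verified that they contain $abc_D$ for $D \ge 2$. We therefore keep $abc_D$ as a hypothesis. Any form of the $abc$ theorem in bounded degree whose logarithmic error term is at most linear in $\delta_K$ makes Theorem~\ref{thm:main} unconditional.
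\end{rem}

For $D = 2$, Theorem~\ref{thm:main} gives Conjecture~\ref{conj:quad} up to finitely many parameters. We label graphs as in \cite[App. A]{doyle}.

\begin{cor}\label{cor:quad}
Assume $abc_2$. There is a finite set $E$ of algebraic numbers such that, for every quadratic field $K$ and every $c \in K \setminus E$, the graph $G(f_c,K)$ is one of
\begin{gather*}
0,\ 4(1,1),\ 4(2),\ 6(1,1),\ 6(2),\ 6(3),\ 8(1,1)a,\ 8(1,1)b,\ 8(2)a,\ 8(2)b,\\
8(2,1,1),\ 8(3),\ 8(4),\ 10(2,1,1)a,\ 10(2,1,1)b,\ 10(3,1,1),\ 10(3,2).
\end{gather*}
In particular, $\#\PrePer(f_c,K) \le 11$ for these $c$.
\end{cor}

We do not determine $E$ or $B(D)$, so the bound $15$ itself is not established here.

The proof has two parts. From a long orbit $z_0,z_1,z_2,\ldots$ we form the cross-ratio of
\[ z_0,\quad z_1,\quad -z_2,\quad z_3. \]
On average along the orbit, and up to small errors, its height is at least $\frac{17}{16}\cdot\frac12 h(c)$, while its radical is at most $\frac12 h(c)$. This margin is useless when $K$ varies unless $\delta_K$ can be controlled, and the general estimate \cite{silverman84} gives only $\delta_K = O_D(1 + h(c))$. The other part of the proof supplies the missing control. For periodic points it reads as follows, and it requires no hypothesis.

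\begin{thm}\label{thm:disc_intro}
For every $D \ge 1$ and $\varepsilon > 0$ there is an $N = N(D,\varepsilon)$ with the following property. If $\alpha$ has exact period at least $N$ for $f_c$, and if $K = \bbQ(c,\alpha)$ is a number field of degree at most $D$, then
\[ \log|\disc K| \le \varepsilon\, h(c). \]
\end{thm}

Several ideas come from earlier work. Applying the product formula to the differences of preperiodic points is the method of Benedetto \cite{benedetto} and Baker \cite{baker}. Playing equidistribution at the bad places against an inequality of $abc$ type is Looper's strategy \cite{looper1,looper2}. The description of orbits at a bad place is standard; see \cite{cg}. The proof of Theorem~\ref{thm:disc_intro} uses an interpolation determinant in the manner of \cite{hb}, written in the basis of products of iterates used by Baker and Rumely \cite{br}. What we add are the particular cross-ratio above and the comparison of an orbit with its Galois conjugates at the ramified primes.

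The article is organized as follows. In \S\ref{sec:heights} we restate the problem in terms of sequences of counterexamples, and in \S\ref{sec:itin} we show that their itineraries at the bad places are equidistributed. We bound the discriminant in \S\ref{sec:disc} and study the cross-ratio in \S\ref{sec:cross}, finishing the proof of Theorem~\ref{thm:main} in \S\ref{sec:main}.

\section{Heights and long orbits}\label{sec:heights}

\subsection{Notation}
For a place $v$ of a number field $L$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\bbQ$, and put $n_v := [L_v:\bbQ_v]/[L:\bbQ]$. Then $h(a) = \sum_v n_v\log^+|a|_v$, and $\sum_v n_v \log|a|_v = 0$ for $a \ne 0$. If $v$ is finite, with prime ideal $\mathfrak p$, let $q_v$ be the least positive value of $\log|\cdot|_v$ on $L^\times$, so that
\[ n_vq_v = \frac{\log \mathrm N\mathfrak p}{[L:\bbQ]}. \]
We call $v$ \textbf{odd} if it is finite and $v \nmid 2$. Set $\theta_v := 0$ if $v$ is odd and $\theta_v := \log 4$ otherwise. Set $\kappa_v := 2$ if $v$ is archimedean and $\kappa_v := 1$ otherwise. For $c \in L$, define
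\[
\lambda_v := \tfrac12\log^+|c|_v, \qquad \rho_v := \exp(\lambda_v), \qquad H := \sum_v n_v\lambda_v = \tfrac12 h(c).
\]
The function $G_v(z) := \lim_n 2^{-n}\log^+|f_c^n(z)|_v$ is nonnegative and satisfies $G_v \circ f_c = 2G_v$. We have $\hhat_c = \sum_v n_vG_v$, and $\hhat_c$ vanishes exactly at the preperiodic points \cite[\S\S 3.4--3.5]{silverman}.

\begin{lem}\label{lem:escape}
If $|z|_v > \kappa_v\rho_v$, then $G_v(z) \ge \log(|z|_v/\kappa_v) > \lambda_v$. Consequently, for every $z$,
\begin{equation}\label{eq:local}
\log^+|z|_v \le \lambda_v + \log\kappa_v + G_v(z).
\end{equation}
\end{lem}

\begin{proof}
Since $|c|_v \le \rho_v^2$, the hypothesis gives $|f_c(z)|_v/\kappa_v \ge (|z|_v/\kappa_v)^2$. In particular $f_c(z)$ also satisfies the hypothesis, and the first claim follows by iteration. The inequality \eqref{eq:local} follows from it when $|z|_v > \kappa_v\rho_v$, and is clear otherwise.
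\end{proof}

Summing \eqref{eq:local} over all places yields
\begin{equation}\label{eq:northcott}
h(z) \le H + \log 2 + \hhat_c(z).
\end{equation}

\subsection{Exceptional sequences}
We will work with infinite sequences of pairs $(c,\alpha)$ of algebraic numbers, suppressing the index of the sequence. For each term we write
\[ K := \bbQ(c,\alpha), \qquad \alpha_i := f_c^i(\alpha). \]
The word \emph{eventually} means ``for all but finitely many terms,'' and $o(\cdot)$ refers to the limit along the sequence with all auxiliary parameters held fixed.

\begin{defn}\label{defn:exc}
A sequence of pairs $(c,\alpha)$ is \textbf{exceptional of degree $D$} if $[K:\bbQ] = D$ for every term and
\begin{itemize}
\item[(a)] for each $N$, the points $\alpha_0,\ldots,\alpha_N$ are eventually distinct;
\item[(b)] $H \to \infty$ and $\hhat_c(\alpha) = o(H)$.
\end{itemize}
It is \textbf{reduced} if, in addition,
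\begin{itemize}
\item[(c)] for each $i$, we eventually have $\bbQ(c,\alpha_i) = K$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:reduction}
If either conclusion of Theorem~\ref{thm:main} fails for $D$, then there is a reduced exceptional sequence of degree at most $D$.
\end{lem}

\begin{proof}
A finite point whose orbit has at most $n$ elements is a root of $f_c^j - f_c^i$ for some $i < j \le n$, and the number of such roots is bounded in terms of $n$. So if (A) fails, there is a sequence with $[K:\bbQ] \le D$ in which $\alpha$ is preperiodic and the size of its orbit tends to infinity. If (B) fails, there is a sequence with $[K:\bbQ] \le D$ in which $\alpha$ has infinite orbit and the positive numbers $\hhat_c(\alpha)/\max\{1,h(c)\}$ tend to zero.

In either case (a) holds, and no pair occurs infinitely often. By \eqref{eq:northcott} and Northcott's theorem, $H \to \infty$, so (b) holds. A subsequence has constant degree and is therefore exceptional.

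Now choose an exceptional sequence of the least possible degree. If (c) failed for some $i$, then a subsequence of the pairs $(c,\alpha_i)$ would be exceptional of smaller degree.
\end{proof}

Given an exceptional sequence, choose for each term a number field $L \supseteq K$, and fix an integer $n$, the \textbf{level}. A place $v$ of $L$ is \textbf{escaping} if $|\alpha_i|_v > \kappa_v\rho_v$ for some $0 \le i \le n$. (No place is escaping when $\alpha$ is preperiodic.) Our errors will be measured by
\begin{equation}\label{eq:error}
e_v := \theta_v + 2^nG_v(\alpha), \qquad\text{which satisfies}\qquad \sum_v n_ve_v = 2\log 4 + 2^n\hhat_c(\alpha) = o(H).
\end{equation}

\begin{lem}\label{lem:errors}
Let $v$ be a place of $L$.
\begin{enumerate}
\item For $0 \le i,j \le n$, both $\log^+|\alpha_i|_v$ and $\log^+|\alpha_i \pm \alpha_j|_v$ are at most $\lambda_v + e_v$.
\item If $v$ is escaping, then $\lambda_v \le e_v$. If $v$ is also finite, then $q_v \le e_v$.
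\end{enumerate}
\end{lem}

\begin{proof}
Part (A) follows from \eqref{eq:local}, since $2\log\kappa_v \le \theta_v$. For (B), choose $i \le n$ with $|\alpha_i|_v > \kappa_v\rho_v$. By Lemma~\ref{lem:escape},
\[ e_v \ge G_v(\alpha_i) \ge \log(|\alpha_i|_v/\kappa_v) > \lambda_v \ge 0. \]
If $v$ is finite, then the positive number $\log|\alpha_i|_v$ is at least $q_v$.
\end{proof}

\section{Itineraries at the bad places}\label{sec:itin}

\subsection{Symbols and distances}\label{sub:symbols}
Let $v$ be a place with $\lambda_v > \theta_v$, so that $\rho_v > 1$ if $v$ is odd and $\rho_v > 4$ otherwise. Fix $s \in \overline{L_v}$ with $s^2 = -c$. Then $|s|_v = \rho_v$ and $f_c(z) = (z-s)(z+s)$.

Suppose that $|f_c(z)|_v \le \kappa_v\rho_v$. The factors $z \pm s$ differ by $2s$, so the larger has absolute value at least $\rho_v/2$ if $v \mid 2$, and at least $\rho_v$ otherwise. Hence there is a unique sign $\chi_v(z) \in \{\pm1\}$, the \textbf{symbol} of $z$, for which
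\begin{equation}\label{eq:symbol}
|z - \chi_v(z)s|_v \le
\begin{cases} 1 & \text{if $v$ is odd},\\ 2 & \text{otherwise.}\end{cases}
\end{equation}
Clearly $\chi_v(-z) = -\chi_v(z)$. If $v$ is odd and $z \in L$, then $|z|_v = \rho_v > 1$, and therefore
\begin{equation}\label{eq:even}
q_v \le \lambda_v.
\end{equation}
If $z$ and $w$ have opposite symbols, then by \eqref{eq:symbol} the distance $|z-w|_v$ equals $\rho_v$ when $v$ is odd, equals $\rho_v/2$ when $v \mid 2$, and lies in $[\rho_v,3\rho_v]$ when $v$ is archimedean. In every case,
\begin{equation}\label{eq:opposite}
\big|\log|z-w|_v - \lambda_v\big| \le \theta_v.
\end{equation}

Now fix $k \ge 1$, and suppose that $f_c^j(z)$ and $f_c^j(w)$ have absolute value at most $\kappa_v\rho_v$ for $0 \le j \le k$. Let $\ell_v(z,w)$ be the least $j \in \{0,\ldots,k-1\}$ for which $f_c^j(z)$ and $f_c^j(w)$ have opposite symbols, and let $\ell_v(z,w) := k$ if there is no such $j$.

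\begin{lem}\label{lem:distance}
With $\ell = \ell_v(z,w)$, we have $\log|z-w|_v \le (1-\ell)\lambda_v + (k+1)\theta_v$. If $\ell < k$, then also $\log|z-w|_v \ge (1-\ell)\lambda_v - (k+1)\theta_v$.
\end{lem}

\begin{proof}
We use the identity
\[ f_c^\ell(z) - f_c^\ell(w) = (z-w)\prod_{j<\ell}\big(f_c^j(z) + f_c^j(w)\big). \]
Each factor in the product is a difference of two points with opposite symbols, so \eqref{eq:opposite} applies to it. The logarithm of the absolute value of the left side is always at most $\lambda_v + \theta_v$. When $\ell < k$, it is at least $\lambda_v - \theta_v$ by \eqref{eq:opposite}.
\end{proof}

\subsection{Equidistribution}\label{sub:equi}
Fix an exceptional sequence and an integer $N$. We work over $L = K$ at level $2N$. Let $S$ be the set of places that are not escaping and satisfy $\lambda_v > \theta_v$. For $v \notin S$ we have $\lambda_v \le e_v$. Thus \eqref{eq:error} and Lemma~\ref{lem:errors} give
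\begin{equation}\label{eq:offS}
\sum_{v \in S} n_v\lambda_v = H - o(H), \qquad \log^+|\alpha_i \pm \alpha_j|_v \le 2e_v \quad (v \notin S,\ \ i,j \le 2N).
\end{equation}
For $v \in S$, $0 \le i < N$, and $m \le N$, the \textbf{itinerary} of length $m$ of $\alpha_i$ is
\[ I_v^m(\alpha_i) := \big(\chi_v(\alpha_i),\ldots,\chi_v(\alpha_{i+m-1})\big) \in \{\pm1\}^m. \]

\begin{prop}\label{prop:equi}
Let $\psi : \{\pm1\}^m \to \bbR$ have mean value $\overline\psi$, and let $\eta > 0$. For each sufficiently large $N$, we eventually have
\[
\left|\frac1N\sum_{i<N}\sum_{v\in S} n_v\lambda_v\,\psi\big(I_v^m(\alpha_i)\big) - \overline\psi H\right| \le \eta H.
\]
\end{prop}

\begin{proof}
Take $N \ge m^2$, and define $\ell_v$ using $k := \lfloor\sqrt N\rfloor$. For $v \in S$ and $w \in \{\pm1\}^t$ with $t \le k$, let $p_v(w)$ be the proportion of indices $i < N$ with $I_v^t(\alpha_i) = w$, and put
\[ V_v(t) := \sum_{w \in \{\pm1\}^t}\big(p_v(w) - 2^{-t}\big)^2 = \sum_{w \in \{\pm1\}^t}p_v(w)^2 - 2^{-t}. \]
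The number of ordered pairs of distinct indices $i,j < N$ with $\ell_v(\alpha_i,\alpha_j) \ge t$ is $N^2(2^{-t} + V_v(t)) - N$. Summing over $1 \le t \le k$ gives
\[ \sum_{i \ne j}\big(1 - \ell_v(\alpha_i,\alpha_j)\big) \le N^2\big(2^{-k} + k/N - V_v(m)\big). \]
The product $\prod_{i \ne j}(\alpha_i - \alpha_j)$ is eventually nonzero. Apply the product formula to it, using Lemma~\ref{lem:distance} for $v \in S$ and \eqref{eq:offS} for $v \notin S$. The result is
\[ \sum_{v\in S} n_v\lambda_vV_v(m) \le \big(2^{-k} + k/N + o(1)\big)H. \]
Let $\|\psi\|^2 := \sum_w\psi(w)^2$. By the Cauchy--Schwarz inequality, used twice,
\[
\sum_{v\in S} n_v\lambda_v\Big|\sum_w p_v(w)\psi(w) - \overline\psi\Big| \le \|\psi\|\sum_{v\in S} n_v\lambda_vV_v(m)^{1/2} \le \|\psi\|\big(2^{-k} + k/N + o(1)\big)^{1/2}H.
\]
Since $2^{-k} + k/N \to 0$ as $N \to \infty$, the proposition follows from the first part of \eqref{eq:offS}.
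\end{proof}

\section{The field of definition of a long orbit}\label{sec:disc}

In this section we prove the following unconditional result.

\begin{thm}\label{thm:disc}
Every reduced exceptional sequence satisfies $\delta_K = o(H)$.
\end{thm}

We first explain how it implies Theorem~\ref{thm:disc_intro}.

\begin{proof}[Proof of Theorem~\ref{thm:disc_intro}]
Otherwise there is a sequence of pairs $(c,\alpha)$, of constant degree, in which the period of $\alpha$ tends to infinity and $\log|\disc K| > \varepsilon h(c)$. By \eqref{eq:northcott} and Northcott's theorem, $H \to \infty$, so the sequence is exceptional. It is reduced because $\alpha$ lies in the forward orbit of every $\alpha_i$. This contradicts Theorem~\ref{thm:disc}.
\end{proof}

Fix a reduced exceptional sequence of degree $D$. We may assume that $D \ge 2$. For each term, let $L$ be the Galois closure of $K$ over $\bbQ$, and choose an embedding $\tau : K \to L$ other than the inclusion. Write $c' := \tau(c)$ and $\alpha_i' := \tau(\alpha_i)$. The pairs $(c',\alpha_0')$ form an exceptional sequence with the same values of $H$, and we write $\lambda_v'$, $e_v'$, $\chi_v'$ for the quantities attached to it. Define
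\[
R_\tau := \{\text{finite places $v$ of $L$} : |a - \tau(a)|_v < 1 \text{ for all } a \in \calO_K\}.
\]
If $v \in R_\tau$, then $|\cdot|_v$ and $|\tau(\cdot)|_v$ determine the same prime of $K$. Hence, for $a \in K$,
\begin{equation}\label{eq:inertia}
|\tau(a)|_v = |a|_v, \qquad\text{and}\qquad |a - \tau(a)|_v < 1 \ \text{ whenever } |a|_v \le 1.
\end{equation}
We will show that $R_\tau$ is small by constructing a nonzero determinant that is highly divisible at the places of $R_\tau$.

\subsection{A zero estimate}
The nonvanishing rests on the known description of invariant curves.

\begin{prop}\label{prop:invariant}
Let $c,c' \in \bbC \setminus \{0,-2\}$, and let $Y \subset \bbA^2$ be an irreducible curve that is neither a horizontal nor a vertical line. Suppose that $(f_c^j,f_{c'}^j)$ maps $Y$ onto itself for some $j \ge 1$. Then $c = c'$, and $Y$ is given by $y = f_c^m(x)$ or by $x = f_c^m(y)$ for some $m \ge 0$.
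\end{prop}

\begin{proof}
The coordinate projections of $Y$ have finite fibers, so every point of $Y$ whose first coordinate is preperiodic for $f_c$ has second coordinate preperiodic for $f_{c'}$. Ghioca, Nguyen, and Ye \cite[Thm. 1.4]{gny} proved that, for $c,c' \notin \{0,-2\}$, an irreducible curve dominating both axes can contain infinitely many such points only if $c = c'$.

The map $f_c$ is conjugate neither to a power map nor, up to sign, to a Chebyshev polynomial. For such a map, Medvedev and Scanlon \cite[Thm. 6.24]{medsca} proved that $Y$ is given by $y = g(x)$ or $x = g(y)$, where $g$ is a nonconstant polynomial commuting with an iterate of $f_c$. Since $f_c$ has the least possible degree among nonlinear polynomials with this property, \cite[Prop. 2.3]{nguyen} shows that $g = f_c^m \circ \mu$, where $\mu(z) = az + b$ commutes with an iterate
\[ f_c^n(z) = z^{2^n} + 2^{n-1}cz^{2^n-2} + \cdots. \]
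Comparing the top three coefficients gives $a^{2^n-1} = 1$, $b = 0$, and $a^{2^n-2} = a$. Thus $a^2 = 1$ and $a$ has odd order, so $\mu$ is the identity.
\end{proof}

\begin{lem}\label{lem:zero}
For each $r \ge 2$ there is an $N$ such that, eventually, no nonzero polynomial of total degree less than $r$ vanishes at all of the points $P_i := (\alpha_i,\alpha_i')$ with $0 \le i < N$.
\end{lem}

\begin{proof}
Choose $N$ so large that $(N/(2r) - 1)/(2r) > 4^rr^2$. We consider only terms for which $c,c' \notin \{0,-2\}$ and for which the points $\alpha_i$ with $i \le N + Dr$ are distinct and satisfy $\bbQ(c,\alpha_i) = K$.

If the conclusion fails, then some irreducible curve $Y$ of degree less than $r$ contains $P_i$ for at least $N/r$ indices $i < N$. Fewer than $N/(2r)$ of the gaps between consecutive such indices exceed $2r$, so some gap $j \le 2r$ occurs more than $4^rr^2$ times. Put $\Phi := (f_c,f_{c'})$. Then $Y$ meets the curve $\Phi^{-j}(Y)$, whose degree is less than $4^rr$, in more than $4^rr^2$ points. By B\'ezout's theorem $Y \subseteq \Phi^{-j}(Y)$, and so $\Phi^j(Y) = Y$, as $\Phi$ is finite. The $P_i$ have distinct first coordinates and distinct second coordinates, so Proposition~\ref{prop:invariant} applies.

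We conclude that $\tau(c) = c$ and that, for some $i < N$ and $0 \le m < r$, either $\tau(\alpha_i) = \alpha_{i+m}$ or $\tau(\alpha_{i+m}) = \alpha_i$. Each of $\alpha_i$ and $\alpha_{i+m}$ generates $K$ over $\bbQ(c)$, so $\tau$ is an automorphism of $K$. Choose $\sigma \in \{\tau,\tau^{-1}\}$ with $\sigma(\alpha_i) = \alpha_{i+m}$. Since $\sigma$ commutes with $f_c$ and $\sigma^D$ is the identity, we have $\alpha_i = \alpha_{i+Dm}$, which forces $m = 0$. But then $\tau$ fixes $\bbQ(c,\alpha_i) = K$, contrary to the choice of $\tau$.
\end{proof}

\subsection{The determinant}
Fix $k \ge 2$, and put $r := 2^k$ and $M := r(r+1)/2$. Thus $M$ is the number of pairs $(a,b)$ of nonnegative integers with $a + b < r$. Let $N$ be given by Lemma~\ref{lem:zero}, and work over $L$ at level $N + k$. Eventually there is a set $I$ of $M$ indices less than $N$ for which
\[ \Delta := \det\big(\alpha_i^a(\alpha_i')^b\big)_{i \in I,\ a+b<r} \in L \]
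is nonzero. If $a = \sum a_j2^j$ and $b = \sum b_j2^j$ are binary expansions, let
\[ F_{a,b}(x,y) := \prod_{j \ge 0} f_c^j(x)^{a_j}f_{c'}^j(y)^{b_j}. \]
This polynomial is $x^ay^b$ plus terms of smaller total degree, so
\begin{equation}\label{eq:Delta}
\Delta = \det\big(F_{a,b}(P_i)\big)_{i \in I,\ a+b<r}.
\end{equation}
Each entry in \eqref{eq:Delta} is a product of at most $k$ points from each of the two orbits. By Lemma~\ref{lem:errors}(A), every place $v$ satisfies
\begin{equation}\label{eq:trivial}
\log|\Delta|_v \le Mk(\lambda_v + \lambda_v' + e_v + e_v') + (\kappa_v - 1)\log M!.
\end{equation}
At the places of $R_\tau$ we can do much better.

\begin{lem}\label{lem:divisible}
If $v \in R_\tau$ is odd and not escaping, then
\[ \log|\Delta|_v \le Mk(\lambda_v + \lambda_v') - \frac{Mr}{16}\,q_v. \]
\end{lem}

\begin{proof}
By \eqref{eq:inertia}, $\lambda_v' = \lambda_v$, and $v$ is not escaping for the conjugate orbit either. Let $\calO$ be the valuation ring of $\overline{L_v}$ and $\frakm$ its maximal ideal. If $\lambda_v = 0$, put $s = s' = 1$. If $\lambda_v > 0$, let $s$ and $s'$ be square roots of $-c$ and $-c'$, with signs chosen so that $\chi_v(\alpha_0) = \chi_v'(\alpha_0') = 1$. In both cases $|s|_v = |s'|_v = \rho_v$. Define the polynomials
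\[
x_j := f_c^j(x)/s, \qquad y_j := f_{c'}^j(y)/s', \qquad \beta_{a,b} := \prod_{j\ge0}x_j^{a_j}y_j^{b_j}, \qquad g := x_0 - y_0.
\]

\textbf{Step 1: a lattice of polynomials.} The $\beta_{a,b}$ with $a,b \ge 0$ form a basis of $\overline{L_v}[x,y]$. Let $A$ be their $\calO$-span. We have
\[
x_j^2 = x_{j+1} - c \quad\text{if } \lambda_v = 0, \qquad\qquad x_j^2 = 1 + x_{j+1}/s \quad\text{if } \lambda_v > 0,
\]
and similarly for $y_j$. These relations have coefficients in $\calO$ and lower the number of factors in a monomial, so $A$ is a ring. Its elements of total degree less than $r$ form a free $\calO$-module $A_r$, with basis $\{\beta_{a,b} : a + b < r\}$. Since $v$ is not escaping, the elements of $A_r$ take values in $\calO$ at every $P_i$ with $i \in I$.

\textbf{Step 2: we have $\log|g(P_i)|_v \le -q_v$ for $i \in I$.} If $\lambda_v = 0$, then $g(P_i) = \alpha_i - \alpha_i'$ lies in $L$, and it lies in $\frakm$ by \eqref{eq:inertia}. Suppose that $\lambda_v > 0$. By \eqref{eq:symbol}, the units $\alpha_i/\alpha_0$ and $\alpha_i'/\alpha_0'$ are congruent modulo $\frakm$ to $\chi_v(\alpha_i)$ and $\chi_v'(\alpha_i')$, respectively. By \eqref{eq:inertia} they are congruent to each other. As $v$ is odd, the two symbols are equal. Now \eqref{eq:symbol} and \eqref{eq:even} give $\log|g(P_i)|_v \le -\lambda_v \le -q_v$.

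\textbf{Step 3: independence.} We claim that the elements
\begin{equation}\label{eq:elements}
g^{r/2}\beta_{a,b} \in A_r, \qquad a + b < r/2, \quad b \text{ even},
\end{equation}
are linearly independent in $A/\frakm A$. If $\lambda_v = 0$, this is clear, because $A/\frakm A$ is the polynomial ring $(\calO/\frakm)[x,y]$.

If $\lambda_v > 0$, then $x_j^2 = y_j^2 = 1$ in $A/\frakm A$. Hence $A/\frakm A = W \oplus Wy_0$, where the subring $W$ is spanned by the $\beta_{a,b}$ with $b$ even. For $w \in W$ we have $gw = x_0w - wy_0$, so multiplication by $g$ is injective on $W$. Moreover $g^2 = 2x_0g$ in $A/\frakm A$, so $g^{r/2}$ is a unit multiple of $g$ there. This proves the claim.

\textbf{Step 4: conclusion.} At least half of the pairs with $a + b < r/2$ have $b$ even, so there are at least $r(r+2)/16 \ge M/8$ elements in \eqref{eq:elements}. By Step 3 they extend to a basis of $A_r$ over the local ring $\calO$. A change of basis multiplies the determinant of values at the $P_i$ by a unit, so Steps 1 and 2 give
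\[ \log\big|\det\big(\beta_{a,b}(P_i)\big)\big|_v \le -\frac M8\cdot\frac r2\cdot q_v. \]
Finally, for $a + b < r$, the polynomial $F_{a,b}$ is $\beta_{a,b}$ times a scalar of absolute value at most $\rho_v^{2k}$. The lemma follows from \eqref{eq:Delta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Apply the product formula to $\Delta$, using Lemma~\ref{lem:divisible} where it applies and \eqref{eq:trivial} elsewhere. By \eqref{eq:error},
\[ \frac{Mr}{16}\sum_{\substack{v \in R_\tau \text{ odd,}\\ \text{not escaping}}} n_vq_v \le 2MkH + o(H). \]
The places above $2$ contribute at most $\log 2$ to $\sum n_vq_v$, and the finite escaping places contribute $o(H)$ by Lemma~\ref{lem:errors}(B). Therefore
\[ \sum_{v\in R_\tau} n_vq_v \le \left(\frac{32k}{2^k} + o(1)\right)H. \]
Since $k$ is arbitrary, the left side is $o(H)$. We may choose $\tau$, for each term, so as to maximize the left side. The sum over all $D - 1$ choices of $\tau$ is therefore also $o(H)$.

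Suppose that a rational prime $p$ ramifies in $K$, and let $v$ be a place of $L$ above a ramified prime of $K$ over $p$. The inertia group of $v$ over $\bbQ$ does not fix $K$ pointwise, so one of its elements restricts to an embedding $\tau$, other than the inclusion, with $v \in R_\tau$. Also $\log p \le [L:\bbQ]n_vq_v \le D!\,n_vq_v$. Thus
\[ \sum_{p \mid \disc K}\log p = o(H). \]
The exponent of any prime in $\disc K$ is bounded in terms of $D$ \cite[Ch. III, \S6]{serre}, so $\delta_K = o(H)$.
\end{proof}

\section{A cross-ratio of large height}\label{sec:cross}

For a point $z$ with iterates $z_j := f_c^j(z)$, define
\begin{equation}\label{eq:u}
u(z) := \frac{(z_0 - z_1)(z_2 + z_3)}{(z_0 + z_2)(z_3 - z_1)}, \qquad\text{so that}\qquad 1 - u(z) = \frac{(z_3 - z_0)(z_1 + z_2)}{(z_0 + z_2)(z_3 - z_1)}.
\end{equation}
If $z_a = \pm z_b$, then $z_{a+1} = z_{b+1}$. So the six factors appearing in \eqref{eq:u} are nonzero whenever $z_1,\ldots,z_4$ are distinct, and in that case $u(z) \notin \{0,1,\infty\}$.

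\begin{thm}\label{thm:cross}
Fix an exceptional sequence and $\eta > 0$. For each sufficiently large $N$, we eventually have
\begin{enumerate}
\item $\displaystyle \frac1N\sum_{i<N}\rad_K\big(u(\alpha_i)\big) \le (1+\eta)H$; and
\item $\displaystyle \frac1N\sum_{i<N}h\big(u(\alpha_i)\big) \ge \left(\frac{17}{16} - \eta\right)H$.
\end{enumerate}
\end{thm}

We use the notation of \S\ref{sub:equi}. In both parts of the proof we first fix a large integer $k$, with which we define $\ell_v$, and then take $N \ge k + 3$. For $v \in S$, $z = \alpha_i$ with $i < N$, and $0 \le a < b \le 3$, the numbers $\ell_v(\pm z_a,\pm z_b)$ are then defined, and they depend only on the itinerary
\[ I_v^{k+3}(z) = (\chi_0,\ldots,\chi_{k+2}). \]

\subsection{The radical}

\begin{proof}[Proof of Theorem~\ref{thm:cross}(A)]
Up to sign, each of the six factors has the form $\xi(z) = z_a - \omega z_b$ with $a < b$ and $\omega = \pm1$. For $1 \le t \le k$, we have $\ell_v(z_a,\omega z_b) \ge t$ if and only if
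\[ \chi_a = \omega\chi_b \qquad\text{and}\qquad \chi_{a+j} = \chi_{b+j} \quad (1 \le j < t). \]
Each of these $t$ conditions involves a symbol that does not appear in the preceding ones. They therefore hold for a proportion $2^{-t}$ of all itineraries, and $1 - \ell_v(z_a,\omega z_b)$ has mean value $2^{-k}$. By Lemma~\ref{lem:distance} and Proposition~\ref{prop:equi}, for large $N$ we eventually have
\begin{equation}\label{eq:onS}
\frac1N\sum_{i<N}\sum_{v\in S}n_v\log|\xi(\alpha_i)|_v \le 2^{1-k}H.
\end{equation}
For $v \notin S$, the bound \eqref{eq:offS} gives $\big|\log|\xi(\alpha_i)|_v\big| \le 4e_v - \log|\xi(\alpha_i)|_v$. The product formula and \eqref{eq:onS} then yield
\begin{equation}\label{eq:almostunit}
\frac1N\sum_{i<N}\sum_{v\notin S}n_v\big|\log|\xi(\alpha_i)|_v\big| \le \big(2^{1-k} + o(1)\big)H.
\end{equation}

Now $\rad_K(u(\alpha_i))$ is a sum of terms $n_vq_v$. The places above $2$ contribute at most $\log 2$. The odd places in $S$ contribute at most $H$, by \eqref{eq:even}. If a place $v \notin S$ contributes, then one of the six factors $\xi(\alpha_i)$ is not a unit at $v$, so $q_v \le \big|\log|\xi(\alpha_i)|_v\big|$. By \eqref{eq:almostunit}, the average of the radicals is at most $(1 + 12\cdot2^{-k} + o(1))H$. It remains to choose $k$ with $12\cdot 2^{-k} < \eta$.
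\end{proof}

\subsection{The height}

\begin{proof}[Proof of Theorem~\ref{thm:cross}(B)]
Given an itinerary, put $t_j := 0$ if $\chi_j = \chi_{j+1}$ and $t_j := 1$ otherwise. Thus $\chi_j = \chi_{j+2}$ if and only if $t_j = t_{j+1}$. Let $Z$ be the number of consecutive zeros at the start of $t_3,t_4,\ldots,t_{k+1}$. Passing from $z_2$ to $-z_2$ changes the first symbol of its itinerary and no other. When $Z \le k - 4$, we may therefore read off the entries of the following table.

\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|l||c|c|c|c||c|}
\hline
t_0t_1t_2 & \ell_v(z_0,z_1) & \ell_v(-z_2,z_3) & \ell_v(z_0,-z_2) & \ell_v(z_1,z_3) & \psi\\
\hline
000 & 3+Z & 0 & 0 & 1+Z & 2\\
001 & 2 & 1+Z & 0 & 0 & 3+Z\\
011,\ Z \ge 1 & 1 & 1+Z & 2 & 1 & Z-1\\
101 & 0 & 1+Z & 1 & 0 & Z\\
111,\ Z \ge 1 & 0 & 1+Z & 0 & 1 & Z\\
\hline
\end{array}
\]

Here $\psi$ is the sum of the first two lengths minus the sum of the last two. Set $\psi := 0$ on all other itineraries, including those with $Z > k - 4$. Every length in the table is less than $k$, so both inequalities of Lemma~\ref{lem:distance} apply to the four factors of $u(z)$. Hence, for every $v \in S$ and $i < N$,
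\[ \log^+\big|u(\alpha_i)^{-1}\big|_v \ge \lambda_v\,\psi\big(I_v^{k+3}(\alpha_i)\big) - 4(k+1)\theta_v; \]
for itineraries outside the table this is trivial. Since $h(u) = h(u^{-1})$, and since the places outside $S$ contribute nonnegatively to the height,
\begin{equation}\label{eq:height}
h\big(u(\alpha_i)\big) \ge \sum_{v\in S}n_v\lambda_v\,\psi\big(I_v^{k+3}(\alpha_i)\big) - 8(k+1)\log 4.
\end{equation}

For a uniformly random itinerary, the $t_j$ are independent and uniform. So $Z$ is independent of $t_0t_1t_2$, and it takes each value $j \le k - 4$ with probability $2^{-j-1}$. We have $\sum_{j\ge0} j2^{-j-1} = 1$ and $\sum_{j\ge1}(j-1)2^{-j-1} = \frac12$. Adding the contributions of the five rows, we find that
\[ \lim_{k\to\infty}\overline\psi = \frac18\left(2 + 4 + \frac12 + 1 + 1\right) = \frac{17}{16}. \]
Choose $k$ with $\overline\psi \ge 17/16 - \eta/3$. Averaging \eqref{eq:height} over $i < N$ and applying Proposition~\ref{prop:equi} with $\eta/3$ completes the proof.
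\end{proof}

\subsection{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that (A) or (B) fails. By Lemma~\ref{lem:reduction}, there is a reduced exceptional sequence of degree at most $D$. Put $\varepsilon = \eta = 1/100$, and fix an $N$ for which Theorem~\ref{thm:cross} holds. Eventually the numbers $u(\alpha_i)$ with $i < N$ all lie in $K \setminus \{0,1\}$. Applying \eqref{eq:abc} to each of them and averaging, we obtain
\[ \left(\frac{17}{16} - \eta\right)H \le (1+\varepsilon)(1+\eta)H + C(1+\delta_K). \]
Here $C$ does not depend on the term, $H \to \infty$, and $\delta_K = o(H)$ by Theorem~\ref{thm:disc}. Dividing by $H$ and passing to the limit gives $1.0525 \le 1.0201$, a contradiction.
\end{proof}

\begin{rem}
Since $\eta$ may be taken arbitrarily small, the proof needs \eqref{eq:abc} for only a single value $\varepsilon < 1/16$.
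\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:quad}]
By Theorem~\ref{thm:main}(A) with $D = 2$, only finitely many graphs occur as $G(f_c,K)$ with $K$ quadratic. Doyle and Krumm \cite{dk} proved that if a graph is isomorphic to $G(f_c,K)$ for infinitely many $c$, each lying in some quadratic field $K$, then it is one of the seventeen graphs listed. We may therefore take $E$ to be the set of all $c$ that realize one of the finitely many other graphs.
\end{proof}

\begin{thebibliography}{99}

\bibitem{baker} M. Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006).

\bibitem{br} M. Baker and R. Rumely, \emph{Equidistribution of small points, rational dynamics, and potential theory}, Ann. Inst. Fourier \textbf{56} (2006).

\bibitem{benedetto} R. L. Benedetto, \emph{Preperiodic points of polynomials over global fields}, J. Reine Angew. Math. \textbf{608} (2007).

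\bibitem{cg} G. S. Call and S. W. Goldstine, \emph{Canonical heights on projective space}, J. Number Theory \textbf{63} (1997).

\bibitem{doyle} J. R. Doyle, \emph{Preperiodic points for quadratic polynomials with small cycles over quadratic fields}, Math. Z. \textbf{289} (2018); arXiv:1509.07098.

\bibitem{dfk} J. R. Doyle, X. Faber, and D. Krumm, \emph{Preperiodic points for quadratic polynomials over quadratic fields}, New York J. Math. \textbf{20} (2014).

\bibitem{dk} J. R. Doyle and D. Krumm, \emph{Quadratic points on dynamical modular curves}, arXiv:2301.00510.

\bibitem{dp} J. R. Doyle and B. Poonen, \emph{Gonality of dynatomic curves and strong uniform boundedness of preperiodic points}, Compos. Math. \textbf{156} (2020).

\bibitem{gny} D. Ghioca, K. D. Nguyen, and H. Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for split rational maps}, J. Eur. Math. Soc. \textbf{21} (2019).

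\bibitem{hb} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002).

\bibitem{jx} Z. Ji and J. Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem{looper1} N. R. Looper, \emph{Dynamical uniform boundedness and the $abc$-conjecture}, Invent. Math. \textbf{225} (2021).

\bibitem{looper2} N. R. Looper, \emph{The uniform boundedness and dynamical Lang conjectures for polynomials}, arXiv:2105.05240.

\bibitem{medsca} A. Medvedev and T. Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. \textbf{179} (2014).

\bibitem{merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996).

\bibitem{ms94} P. Morton and J. H. Silverman, \emph{Rational periodic points of rational functions}, Internat. Math. Res. Notices (1994).

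\bibitem{nguyen} K. D. Nguyen, \emph{Some arithmetic dynamics of diagonally split polynomial maps}, Int. Math. Res. Not. (2015).

\bibitem{poonen} B. Poonen, \emph{The classification of rational preperiodic points of quadratic polynomials over $\bbQ$: a refined conjecture}, Math. Z. \textbf{228} (1998).

\bibitem{serre} J.-P. Serre, \emph{Local fields}, Grad. Texts in Math. 67, Springer, 1979.

\bibitem{silverman84} J. H. Silverman, \emph{Lower bounds for height functions}, Duke Math. J. \textbf{51} (1984).

\bibitem{silverman} J. H. Silverman, \emph{The arithmetic of dynamical systems}, Grad. Texts in Math. 241, Springer, 2007.

\bibitem{vojta} P. Vojta, \emph{A more general $abc$ conjecture}, Internat. Math. Res. Notices (1998).

\bibitem{zhang} R. Zhang, \emph{Dynamical uniform boundedness for unicritical polynomials}, arXiv:2609.13431.

\bibitem{h10} \emph{Hilbert's tenth problem over number fields}, preprint, arXiv:2612.08971.

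\bibitem{ten} \emph{Ten existential witnesses for the integers in the rationals}, preprint, arXiv:2612.50279.

\end{thebibliography}

\end{document}
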